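\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}

\def\eps{\varepsilon}
\def\vp{\varphi}
\def\pa{\partial}
\def\na{\nabla}
\def\R{\mathbb R}
\def\O{\mathcal O}
\def\Tr{\mathrm{Tr}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Uniform regularity of entropic potentials]{Uniform H\"older and Sobolev regularity of entropic optimal transport potentials with measurable densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the potentials of the entropic optimal transport problem between two measurable densities, bounded above and below on arbitrary bounded convex domains. We prove that they satisfy the global $C^{1,\alpha}$ and $W^{2,p}$ estimates (for some $p>1$) of the classical theory, with constants independent of the regularization parameter $\eps$. We also prove that their Hessians converge strongly as $\eps\to0$. For continuous densities we reach every finite $p$, up to the boundary when the domains are $C^{1,1}$. These results follow from a comparison theorem: an entropic potential is within $O(\eps)$ of the exact Brenier potential of a comparable density. Its proof uses only two approximate mass inequalities, of the type on which Jabin and Mellet based their regularity theory for rough measures.
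\end{abstract}

\maketitle

\section{Introduction}

\subsection{Entropic optimal transport}
Optimal transport problems are very often solved after adding an entropy to the cost. The regularized problem can be computed with Sinkhorn's algorithm \cite{Cuturi}, and it produces a smooth map which is widely used in place of the optimal one (see for instance \cite{PNW}). This smoothness degenerates as the regularization vanishes. It is then natural to ask whether the regularized map keeps the regularity of the optimal map, uniformly and under the same assumptions. This article gives a positive answer for the H\"older and Sobolev theory with bounded or continuous densities.

Let $\Omega,\O\subset\R^n$ be bounded convex open sets, and let $\mu=f\,dx$ and $\nu=g\,dy$ be probability measures on $\Omega$ and $\O$ with
\begin{equation}\label{eq:fg}
0<\lambda\le f\le\Lambda\ \mbox{ in }\Omega,\qquad \lambda\le g\le\Lambda\ \mbox{ in }\O .
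\end{equation}
Given $\eps>0$, the entropic problem is to minimize
\[
\int \frac12|x-y|^2\,d\pi+\eps\int\log\frac{d\pi}{d(\mu\otimes\nu)}\,d\pi
\]
among probability measures $\pi$ with marginals $\mu$ and $\nu$. Its unique minimizer is (see \cite{Nutz})
\[
d\pi=k\,d\mu\,d\nu,\qquad k(x,y):=\exp\Big(\frac{x\cdot y-\vp_\eps(x)-\psi_\eps(y)}{\eps}\Big),
\]
where the \emph{entropic potentials} $\vp_\eps,\psi_\eps:\R^n\to\R$ solve the Schr\"odinger system
\begin{equation}\label{eq:S}
\int k(x,y)\,d\nu(y)=1\quad\forall x\in\R^n,\qquad \int k(x,y)\,d\mu(x)=1\quad\forall y\in\R^n .
\end{equation}
We write $\pi_x=k(x,\cdot)\nu$ and $\pi^y=k(\cdot,y)\mu$ for the conditional measures. Differentiating \eqref{eq:S} gives
\begin{equation}\label{eq:cov}
\na\vp_\eps(x)=\int y\,d\pi_x(y),\qquad D^2\vp_\eps(x)=\frac1\eps\,\mathrm{Cov}(\pi_x).
\end{equation}
Thus $\vp_\eps$ is smooth and convex, $\na \vp_\eps$ takes its values in $\O$, and
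\begin{equation}\label{eq:trivial}
\|D^2\vp_\eps\|\le (\diam\O)^2/\eps .
\end{equation}

\subsection{Regularity theory when $\eps=0$}
By Brenier's theorem \cite{Brenier} there is a convex function $u$ on $\Omega$, unique up to a constant, with $\na u\#\mu=\nu$. We call it the Brenier potential from $\mu$ to $\nu$. Its Legendre transform $v$ is the Brenier potential from $\nu$ to $\mu$. The regularity of $u$ is obtained from the Monge-Amp\`ere equation $\det D^2u=f/g(\na u)$, and we will use the following results.

\begin{theorem}\label{thm:classical}
Assume \eqref{eq:fg}. There exist $\alpha\in(0,1)$, $p_0>1$ and $C$, depending only on $n,\lambda,\Lambda,\Omega,\O$, such that (i) and (ii) hold.
\begin{itemize}
\item[(i)] {\rm(Caffarelli \cite{C92a,C92b})} The map $\na u$ is a homeomorphism from $\Omega$ onto $\O$, with inverse $\na v$, and $\|\na u\|_{C^{\alpha}(\overline\Omega)}\le C$.
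\item[(ii)] {\rm(Savin and Yu \cite{SY}, after the interior estimates of \cite{DF,DFS,Schmidt})} $\|D^2u\|_{L^{p_0}(\Omega)}\le C$.
\item[(iii)] {\rm(Caffarelli \cite{C90}; Chen, Liu and Wang \cite{CLW})} Let $f\in C(\overline\Omega)$, $g\in C(\overline\O)$, $p<\infty$ and $\Omega'\subset\subset\Omega$. Then $\|D^2u\|_{L^p(\Omega')}$ is bounded in terms of $n,\lambda,\Lambda,\Omega,\O,p,\Omega'$ and the moduli of continuity of $f$ and $g$. If $\pa\Omega$ and $\pa\O$ are $C^{1,1}$, one can take $\Omega'=\Omega$.
\end{itemize}
\end{theorem}

In (iii) the cited estimates are applied with the right hand side $f/g(\na u)$, whose modulus of continuity is controlled thanks to (i). Wang's examples \cite{Wang} show that $p_0$ must depend on $\Lambda/\lambda$, and that a continuous right hand side does not give a bounded Hessian.

\subsection{The case $\eps>0$ and informal presentation of the results}
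The potentials $\vp_\eps$ converge to the Brenier potential \cite{NW}, but they solve the nonlocal system \eqref{eq:S}, to which Theorem \ref{thm:classical} does not apply.

Bounds on $D^2\vp_\eps$ that are uniform in $\eps$ are known in two situations. The first is that of Caffarelli's contraction theorem and its variants, where the Hessians of $\log f$ and $\log g$ satisfy one-sided bounds; see for instance \cite{FGP,CP}. The second is that of regular data. Gvalani and Koch \cite{GK} proved interior $C^{1,1}$ estimates for H\"older continuous densities. Cheng, Koch and Xiao \cite{CKX} proved global $C^{1,1}$ estimates under $C^{1,\alpha}$ assumptions on the marginals and on their supports. Both papers also treat subquadratic regularizations, which we do not consider. The introduction of \cite{GK} also reports an earlier uniform $C^{1,\alpha}$ estimate for some $\alpha<1$ (reference [1] there), so the main novelty below concerns second derivatives.

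A uniform $C^{1,1}$ bound cannot hold under \eqref{eq:fg} alone, since it would pass to the limit $\eps\to0$. What one can hope for is Theorem \ref{thm:classical}. To our knowledge, it was open for measurable densities, and even for continuous ones, whether $D^2\vp_\eps$ satisfies any uniform bound better than the $L^1$ bound given by convexity.

We show that the three estimates of Theorem \ref{thm:classical} hold for $\vp_\eps$ uniformly in $\eps$, with no additional assumption on the densities or on the domains. We also show that $\det D^2\vp_\eps$ is bounded above, and bounded below outside a thin boundary layer, and that $D^2\vp_\eps$ converges strongly.

Our starting point is the work of Jabin and Mellet \cite{JM} on unregularized transport between measures which are comparable to the Lebesgue measure only above some scale. They observed that the Monge-Amp\`ere equation can be replaced by the two inequalities
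\begin{equation}\label{eq:JM}
\mu(A)\le\nu(\pa u(A)),\qquad \nu(B)\le\mu(\pa v(B)).
\end{equation}
Together with the duality between a section and its polar body, these inequalities control all sections above a critical height. We apply this idea to a problem in which the graph of $\pa u$ is blurred, instead of the measures. The critical height is then $\eps$.

\section{Main assumptions and main results}

\subsection{The measures $\mu$ and $\nu$}
The following is assumed throughout.

\begin{assumption}\label{ass:1}
The sets $\Omega,\O\subset\R^n$ are bounded, open and convex, and the probability densities $f$ and $g$ are Borel functions satisfying \eqref{eq:fg}.
\end{assumption}

We set $K=\Lambda/\lambda$ and, for $\gamma\in(0,1)$,
\[
\omega_g(\gamma):=\sup\big\{|\log g(y)-\log g(y')|\,;\ y,y'\in\O,\ |y-y'|\le\gamma\diam\O\big\}.
\]
We always have $\omega_g\le\log K$, and $\omega_g(0^+)=0$ when $g\in C(\overline\O)$. Assumption \ref{ass:1} is symmetric, so every statement about $\vp_\eps$ has a counterpart for $\psi_\eps$.

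\subsection{Sections and mass inequalities}
For $x\in\overline\Omega$ and $y\in\R^n$ we define
\[
\Gamma(x,y):=\vp_\eps(x)-x\cdot y-\min_{z\in\overline\Omega}\big(\vp_\eps(z)-z\cdot y\big)\ge0 .
\]
The set $S(y,t):=\{x\in\overline\Omega\,;\,\Gamma(x,y)\le t\}$ is the section of $\vp_\eps$ with slope $y$ and height $t$. The set $\pa_t\vp_\eps(x):=\{y\in\O\,;\,\Gamma(x,y)\le t\}$ is an approximate subdifferential.

Our substitute for \eqref{eq:JM} is the following (see Proposition \ref{prop:cond}). For every $\sigma\in(0,1)$ there is $N=N(n,K,\sigma)$ such that, for all Borel sets $A\subset\overline\Omega$ and $B\subset\O$,
\begin{align}
(1-\sigma)\,\mu(A)&\le\nu(B)\quad\mbox{ if }\ \pa_{N\eps}\vp_\eps(x)\subset B\ \mbox{ for all }x\in A,\label{eq:ineq1}\\
(1-\sigma)\,\nu(B)&\le\mu(A)\quad\mbox{ if }\ S(y,N\eps)\subset A\ \mbox{ for all }y\in B.\label{eq:ineq2}
\end{align}

\subsection{Main results}
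The first theorem says that, above the height $\eps$, the effect of the entropy can be absorbed into a bounded change of one density.

\begin{theorem}[Comparison with a Brenier potential]\label{thm:comp}
Let $\eta>\omega_g(0^+)$. There is a constant $C$, depending only on $n,K,\eta$ and $\omega_g$, with the following property. For every $\eps>0$ there exist $w\in C(\overline\Omega)$ with $|w|\le\eta$ and $\int e^w d\mu=1$, and a Brenier potential $u$ from $e^w\mu$ to $\nu$, such that
\[
|\vp_\eps-u|\le C\eps\quad\mbox{ in }\overline\Omega .
\]
For $\eta=\eta_0:=\log(2^{n+2}K)$, the constant depends only on $n$ and $K$.
\end{theorem}

The order $\eps$ is optimal (see the end of Section \ref{sec:holder}). It is also what the Sobolev estimates require: a logarithmic loss here would make them non-uniform.

In the next three theorems, $\alpha$ and $p_0$ are the exponents of Theorem \ref{thm:classical} for the bounds $e^{-\eta_0}\lambda$ and $e^{\eta_0}\Lambda$, and $\beta:=\frac{\alpha}{1+\alpha}$. The constants depend only on $n,\lambda,\Lambda,\Omega,\O$, and $\eps>0$ is arbitrary.

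\begin{theorem}[Global $C^{1,\alpha}$ regularity]\label{thm:holder}
For all $x,x'\in\R^n$,
\[
|\na\vp_\eps(x)-\na\vp_\eps(x')|\le C|x-x'|^\alpha,\qquad \eps\|D^2\vp_\eps(x)\|\le C\eps^{2\beta}.
\]
\end{theorem}

\begin{theorem}[Monge-Amp\`ere inequalities]\label{thm:MA}
Let $F_x:=\{z\,;\,z\cdot D^2\vp_\eps(x)z\le\eps\}$. For all $x\in\overline\Omega$,
\begin{equation}\label{eq:MA}
c\,\frac{|\Omega\cap(x+F_x)|}{|F_x|}\le\det D^2\vp_\eps(x)\le C\,\frac{|\Omega\cap(x+F_x)|}{|F_x|}
\end{equation}
and
\begin{equation}\label{eq:diamF}
\diam\big(\Omega\cap(x+F_x)\big)\le C\eps^\beta .
\end{equation}
In particular $\det D^2\vp_\eps\le C$ in $\Omega$, and $\det D^2\vp_\eps(x)\ge c$ at the points of $\Omega$ where $\dist(x,\pa\Omega)>C\eps^\beta$.
\end{theorem}

Our main results are the following two Sobolev estimates.

\begin{theorem}[Global $W^{2,p_0}$ regularity]\label{thm:sobolev}
We have
\[
\int_\Omega\|D^2\vp_\eps\|^{p_0}\,dx\le C .
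\]
\end{theorem}

\begin{theorem}[$W^{2,p}$ regularity for continuous densities]\label{thm:Wp}
Assume that $f\in C(\overline\Omega)$ and $g\in C(\overline\O)$. For every $p<\infty$ and $\Omega'\subset\subset\Omega$,
\[
\sup_{\eps>0}\int_{\Omega'}\|D^2\vp_\eps\|^p\,dx<\infty .
\]
If $\pa\Omega$ and $\pa\O$ are $C^{1,1}$, one can take $\Omega'=\Omega$.
\end{theorem}

Finally, the rescaled covariance in \eqref{eq:cov} converges to the Jacobian matrix of the optimal map.

\begin{theorem}[Strong convergence]\label{thm:conv}
Let $\vp_0$ be the Brenier potential from $\mu$ to $\nu$. As $\eps\to0$, $\na\vp_\eps\to\na\vp_0$ uniformly in $\overline\Omega$ and strongly in $W^{1,p}(\Omega)$ for $1\le p<p_0$. In the setting of Theorem \ref{thm:Wp}, the convergence holds in $W^{1,p}(\Omega')$ for all $p<\infty$.
\end{theorem}

\subsection{What is new in the method}
Two steps differ from \cite{JM}, where the theory of sections is rebuilt above the critical height.
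\begin{itemize}
\item We use the mass inequalities to produce an exact solution near $\vp_\eps$, after which Theorem \ref{thm:classical} applies as it stands. The function $u$ solves a transport problem whose density is raised where $u>\vp_\eps$ and lowered where $u<\vp_\eps$. If $|u-\vp_\eps|$ were much larger than $\eps$ somewhere, \eqref{eq:ineq1} or \eqref{eq:ineq2} would force a family of sets to grow geometrically. Convexity only allows polynomial growth. The penalization is close in spirit to \cite{Berman}, and the comparison of sublevel sets to Ko\l odziej's argument \cite{Kol}.
\item We pass from the height $\eps$ to pointwise bounds by polarity. The covariance ellipsoid of $\pi_x$ is dual to the section of $\vp_\eps$ of height $\eps$, an instance of the duality for logarithmic Laplace transforms in \cite{KM}. This gives \eqref{eq:MA}. It also bounds $D^2\vp_\eps(x)$ by the $\pi_x$-average of a maximal function of the Hessian of a Brenier potential.
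\end{itemize}
Theorem \ref{thm:conv} comes from an asymptotic equality in the Cram\'er-Rao inequality, whose role in entropic transport was pointed out by Chewi and Pooladian \cite{CP}.

\medskip
\noindent{\bf Outline of the paper:}
Section \ref{sec:prelim} states the properties of the conditional measures (Proposition \ref{prop:cond}) and proves two lemmas on convex functions. Theorem \ref{thm:comp} is proved in Section \ref{sec:comp}, Theorems \ref{thm:holder} and \ref{thm:MA} in Section \ref{sec:holder}, and Theorems \ref{thm:sobolev}--\ref{thm:conv} in Section \ref{sec:sobolev}. Section \ref{sec:cond}, which is independent of the others, contains the proof of Proposition \ref{prop:cond}. The appendix extends the uniform estimates to discretized measures.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
We write $\vp,\psi$ for $\vp_\eps,\psi_\eps$ when $\eps$ is fixed. The positive constants $c$ and $C$ may change from line to line and never depend on $\eps$. The operator norm of a matrix is $\|\cdot\|$, and the polar body of a convex set $E$ is $E^\circ=\{z\,;\,z\cdot e\le1\ \forall e\in E\}$.

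For $x\in\R^n$, the matrix $D^2\vp(x)$ is positive definite by \eqref{eq:cov}. We set
\[
|z|_x:=\big(z\cdot(\eps D^2\vp(x))^{-1}z\big)^{1/2},\qquad E_x:=\{z\,;\,|z|_x\le1\}.
\]
The ellipsoid $F_x$ of Theorem \ref{thm:MA} then satisfies
\begin{equation}\label{eq:polar}
F_x=\eps E_x^\circ,\qquad |E_x|=\det D^2\vp(x)\,|F_x| .
\end{equation}

\subsection{The conditional measures}

\begin{proposition}\label{prop:cond}
\begin{itemize}
\item[(i)] There exist $c_0,c,C$, depending only on $n,\lambda,\Lambda$, such that for all $x\in\R^n$ we have $\na\vp(x)+c_0E_x\subset\O$ and
\begin{align*}
k(x,y)&\ge\frac{c}{|E_x|} &&\forall y\in\na\vp(x)+c_0E_x,\\
k(x,y)&\le\frac{C}{|E_x|}\,e^{-c|y-\na\vp(x)|_x} &&\forall y\in\O .
\end{align*}
\item[(ii)] For every $\sigma\in(0,1)$ there is $N=N(n,K,\sigma)>0$ such that \eqref{eq:ineq1} and \eqref{eq:ineq2} hold.
\end{itemize}
\end{proposition}

\subsection{Two lemmas on convex functions}
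We fix a closed ball $\overline B_{2r}(a)\subset\Omega$. Let $u\in C^1(\Omega)$ be convex with $\na u(\Omega)\subset\O$. For $\tau\in(0,1]$ and $x\in\Omega$ we define
\[
\Theta_\tau(x):=\sup_{0<s\le1,\ b\in\overline B_r(a)}\frac{u(x+s(b-x))-u(x)-s\na u(x)\cdot(b-x)}{s^{1+\tau}} .
\]
This quantity only involves a cone of directions pointing into $\Omega$. The first lemma is a version of the classical co-coercivity inequality which holds up to the boundary.

\begin{lemma}\label{lem:coco}
For all $x,x'\in\Omega$, the vector $q=\na u(x')-\na u(x)$ satisfies
\[
|q|^{1+\tau}\le C\big(1+\Theta_\tau(x)+\Theta_\tau(x')\big)\big(q\cdot(x'-x)\big)^\tau
\]
whenever $\Theta_\tau(x)$ and $\Theta_\tau(x')$ are finite. The constant depends only on $r$ and $\diam\O$.
\end{lemma}

\begin{proof}
We may assume $q\ne0$. Let $e=q/|q|$ and $T=\Theta_\tau(x)+\Theta_\tau(x')$. For $s\in(0,1]$ set $z=(1-s)x+s(a+re)$ and $z'=(1-s)x'+s(a-re)$. By convexity and the definition of $\Theta_\tau$,
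\begin{align*}
u(x')+\na u(x')\cdot(z-x')&\le u(z)\le u(x)+\na u(x)\cdot(z-x)+\Theta_\tau(x)s^{1+\tau},\\
u(x)+\na u(x)\cdot(z'-x)&\le u(z')\le u(x')+\na u(x')\cdot(z'-x')+\Theta_\tau(x')s^{1+\tau}.
\end{align*}
Adding gives $q\cdot(z-z')\le Ts^{1+\tau}$. Since $q\cdot(x'-x)\ge0$, we obtain
\[
q\cdot(x'-x)\ge(1-s)\,q\cdot(x'-x)\ge2sr|q|-Ts^{1+\tau}.
\]
We choose $s^\tau=\min\{r,1/\diam\O\}\,|q|/(1+T)\le1$. Then $q\cdot(x'-x)\ge sr|q|$, and it remains to raise this to the power $\tau$.
\end{proof}

\begin{lemma}\label{lem:max}
If in addition $u\in W^{2,1}(\Omega)$, then $\Theta_1\le C\,\mathcal M(\|D^2u\|\chi_\Omega)$ in $\Omega$, where $\mathcal M$ is the Hardy-Littlewood maximal operator and $C=C(n,\Omega)$.
\end{lemma}

\begin{proof}
Fix $x\in\Omega$, let $m=\mathcal M(\|D^2u\|\chi_\Omega)(x)$, and let $\bar u\ge0$ be $u$ minus its tangent plane at $x$. Taylor's formula holds along almost every ray from $x$, so for $\rho>0$
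\[
\int_{\Omega\cap B_\rho(x)}\bar u\,dz\le\rho^2\int_0^1\!\!\int_{\Omega\cap B_\rho(x)}\|D^2u(x+t(z-x))\|\,dz\,dt\le\rho^2|B_\rho|\,m .
\]
If $z=x+s(b-x)$ with $b\in\overline B_r(a)$, then $B_{sr}(z)\subset\Omega\cap B_{s\diam\Omega}(x)$. By convexity, $\bar u(z)\le\fint_{B_{sr}(z)}\bar u\le Cs^2m$.
\end{proof}

\section{Comparison with a Brenier potential: Proof of Theorem \ref{thm:comp}}\label{sec:comp}

\subsection{A penalized transport problem}
For $u\in C(\overline\Omega)$ we write $u^*(y)=\max_{x\in\overline\Omega}(x\cdot y-u(x))$. At a point where the convex function $u^*$ is differentiable, $\na u^*(y)$ is the unique maximizer. Let $\theta(s)=\max\{-1,\min\{s,1\}\}$.

\begin{lemma}\label{lem:pen}
There is a convex function $u\in C(\overline\Omega)$, having a subgradient in $\overline\O$ at every point of $\overline\Omega$, such that
\[
\na u^*\#\nu=\tilde\mu:=e^w\mu,\qquad w:=\eta\,\theta\Big(\frac{u-\vp}{\eps}\Big).
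\]
In particular $\tilde\mu$ is a probability measure and $u$ is a Brenier potential from $\tilde\mu$ to $\nu$.
\end{lemma}

\begin{proof}
We follow Gangbo's variational argument \cite{Gangbo}. Let $\Xi(s)=\int_0^se^{\eta\theta(t/\eps)}dt$ and
\[
J(u)=\int\Xi(u-\vp)\,d\mu+\int u^*\,d\nu,\qquad u\in C(\overline\Omega).
\]
The function $\hat u(x)=\max_{y\in\overline\O}(x\cdot y-u^*(y))$ satisfies $\hat u\le u$ in $\overline\Omega$ and $\hat u^*\le u^*$ in $\overline\O$. Since $\Xi$ is increasing, $J(\hat u)\le J(u)$. Moreover $\hat u$ is convex and has a subgradient in $\overline\O$ at every point, so these functions are uniformly Lipschitz.

With $m=\hat u(a)$, the difference $J(\hat u)-(\Xi(m)-m)$ is therefore bounded independently of $u$. We have $\Xi(m)-m\to+\infty$ as $|m|\to\infty$, because $e^{-\eta}<1<e^\eta$. By the Arzel\`a-Ascoli theorem $J$ has a minimizer $u$, which we may replace by $\hat u$.

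For $\zeta\in C(\overline\Omega)$, the difference quotients of $s\mapsto(u+s\zeta)^*(y)$ are bounded by $\|\zeta\|_\infty$. At $s=0$ they converge to $-\zeta(\na u^*(y))$ for a.e.\ $y$. The minimality of $u$ thus gives $\int\zeta e^w\,d\mu=\int\zeta(\na u^*)\,d\nu$. Finally $\tilde\mu$ is absolutely continuous, so $\na u(\na u^*(y))=y$ for $\nu$-a.e.\ $y$, and $\na u\#\tilde\mu=\nu$.
\end{proof}

\subsection{Growth of sublevel sets}
Since $\eta>\omega_g(0^+)$, we can fix $\gamma,\sigma\in(0,1)$ such that
\[
b:=(1-\sigma)(1-\gamma)^ne^{\eta-\omega_g(\gamma)}>1 .
\]
When $\eta=\eta_0$ we take $\gamma=\sigma=\frac12$, which gives $b\ge2$. Let $N$ be given by Proposition \ref{prop:cond}-(ii), let $h=N\eps$, and fix an integer $j_0$ with $b^{j_0-1}>K(j_0/\gamma)^n$.

\begin{lemma}\label{lem:growth}
Let $w_1\ge w_2\ge0$ be continuous functions on $\overline\Omega$, with $w_1$ convex and $w_1(x_0)=0$ for some $x_0\in\overline\Omega$. Set
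\[
W=w_1-(1-\gamma)w_2,\qquad V_j=\{x\in\overline\Omega\,;\,W(x)\le jh\}.
\]
Then $\mu(V_{j+1})<b\,\mu(V_j)$ for some $j\in\{1,\dots,j_0-1\}$.
\end{lemma}

\begin{proof}
We have $\gamma w_1\le W\le w_1$. Hence $V_1$ contains $\{w_1\le h\}$, which has positive measure, and $V_j\subset\{w_1\le jh/\gamma\}$. By convexity, the last set lies in the dilation of $\{w_1\le h\}$ by the factor $j/\gamma$ about $x_0$. It follows that
\[
\mu(V_{j_0})\le K(j_0/\gamma)^n\mu(V_1)<b^{j_0-1}\mu(V_1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
Let $u$ be given by Lemma \ref{lem:pen}. We show that $|u-\vp|\le\eps+j_0h=(1+j_0N)\eps$.

Let $\O'$ be the set of points of $\O$ where $u^*$ is differentiable, and write $X=\na u^*$. Thus
\begin{equation}\label{eq:X}
u(z)-u(X(y))\ge y\cdot(z-X(y))\qquad\forall y\in\O',\ z\in\overline\Omega .
\end{equation}
For $p\in\overline\O$, the map $L_p(y)=(1-\gamma)y+\gamma p$ sends $\O$ into itself and moves points by at most $\gamma\diam\O$. Therefore
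\begin{equation}\label{eq:L}
\nu(L_pB)\ge(1-\gamma)^ne^{-\omega_g(\gamma)}\nu(B)\qquad\mbox{for all Borel sets }B\subset\O .
\end{equation}

\noindent{\bf Upper bound.}
Assume that $M:=\max_{\overline\Omega}(u-\vp)>\eps+j_0h$, and let $x_0$ be a maximum point. Let $p\in\overline\O$ be a subgradient of $u$ at $x_0$, and set
\[
w_1=\vp-\vp(x_0)-p\cdot(x-x_0),\qquad w_2=u-u(x_0)-p\cdot(x-x_0).
\]
Then $w_2\ge0$ and $w_1-w_2=M-(u-\vp)\ge0$, so we are in the setting of Lemma \ref{lem:growth}. Up to a constant, $W=\vp-(1-\gamma)u-\gamma\,p\cdot x$. On $V_{j_0}$ we have $u-\vp\ge M-W>\eps$, so $\tilde\mu=e^\eta\mu$ there.

Let $1\le j<j_0$ and $B=\{y\in\O'\,;\,X(y)\in V_j\}$, so that $\nu(B)=\tilde\mu(V_j)=e^\eta\mu(V_j)$. Take $y\in B$, $x=X(y)$ and $x'\in S(L_py,h)$. The definition of the section and \eqref{eq:X} give
\[
\vp(x')-\vp(x)\le L_py\cdot(x'-x)+h,\qquad u(x')-u(x)\ge y\cdot(x'-x).
\]
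Hence $W(x')\le W(x)+h$, that is $S(L_py,h)\subset V_{j+1}$. By \eqref{eq:ineq2} and \eqref{eq:L},
\[
\mu(V_{j+1})\ge(1-\sigma)\,\nu(L_pB)\ge b\,\mu(V_j).
\]
This holds for all $1\le j<j_0$, which contradicts Lemma \ref{lem:growth}.

\medskip
\noindent{\bf Lower bound.}
Assume now that $M:=\max_{\overline\Omega}(\vp-u)>\eps+j_0h$, and let $x_0$ be a maximum point. We take $p=\na\vp(x_0)\in\O$ and
\[
w_1=u-u(x_0)-p\cdot(x-x_0),\qquad w_2=\vp-\vp(x_0)-p\cdot(x-x_0).
\]
Again $w_1\ge w_2\ge0$. Up to a constant, $W=u-(1-\gamma)\vp-\gamma\,p\cdot x$, and this time $\tilde\mu=e^{-\eta}\mu$ on $V_{j_0}$.

Let $1\le j<j_0$ and $B=\bigcup_{x\in V_j}\pa_h\vp(x)$, which is relatively closed in $\O$. By \eqref{eq:ineq1}, $\nu(B)\ge(1-\sigma)\mu(V_j)$. Take $x\in V_j$ and $y\in\pa_h\vp(x)$ with $L_py\in\O'$, and let $x'=X(L_py)$. Then
\[
u(x')-u(x)\le L_py\cdot(x'-x),\qquad\vp(x')-\vp(x)\ge y\cdot(x'-x)-h,
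\]
and so $W(x')\le W(x)+h$. Thus $X$ maps $L_pB\cap\O'$ into $V_{j+1}$, and \eqref{eq:L} gives
\[
\mu(V_{j+1})=e^\eta\tilde\mu(V_{j+1})\ge e^\eta\,\nu(L_pB)\ge b\,\mu(V_j).
\]
This again contradicts Lemma \ref{lem:growth}.
\end{proof}

\section{$C^{1,\alpha}$ regularity and Monge-Amp\`ere inequalities}\label{sec:holder}

\subsection{A pointwise bound on the Hessian}
To estimate $\vp$, we apply Theorem \ref{thm:comp} to the other potential. Given $\eta\in(\omega_f(0^+),\eta_0]$, it provides a probability measure $\tilde\nu=e^w\nu$, with $w\in C(\overline\O)$ and $|w|\le\eta$, and a Brenier potential $v$ from $\tilde\nu$ to $\mu$ such that
\begin{equation}\label{eq:v}
|\psi-v|\le C_\eta\,\eps\quad\mbox{ in }\overline\O .
\end{equation}
From now on, $u$ denotes the Legendre transform of $v$, that is the Brenier potential from $\mu$ to $\tilde\nu$, and $\Theta_\tau$ refers to this function. Theorem \ref{thm:classical} applies to $u$. We set
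\[
E'_x:=\na\vp(x)+\tfrac{c_0}2E_x\subset\O .
\]

\begin{proposition}\label{prop:key}
There is $C$, depending also on $C_\eta$, such that for all $x\in\R^n$ and $y\in E_x'$,
\begin{equation}\label{eq:gap}
v(y)-x\cdot y\le\min_{z\in\overline\O}\big(v(z)-x\cdot z\big)+C\eps,\qquad\na v(y)\in x+CF_x .
\end{equation}
Furthermore, for $\tau\in(0,1]$,
\begin{equation}\label{eq:key}
\big(\eps\|D^2\vp(x)\|\big)^{\frac{1+\tau}2}\le C\eps^\tau\fint_{E'_x}\big(1+\Theta_\tau(\na v(y))\big)\,dy .
\end{equation}
\end{proposition}

\begin{proof}
Let $\bar y=\na\vp(x)$. By Proposition \ref{prop:cond}-(i), $k(x,\cdot)\ge c\sup_\O k(x,\cdot)$ on $\bar y+c_0E_x$. On that set, $\psi(y)-x\cdot y$ is thus within $C\eps$ of its minimum over $\overline\O$. By \eqref{eq:v}, the first inequality in \eqref{eq:gap} holds on all of $\bar y+c_0E_x$.

For $y\in E'_x$ and $z\in\frac{c_0}2E_x$, convexity then gives
\[
(\na v(y)-x)\cdot z\le v(y+z)-v(y)-x\cdot z\le C\eps .
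\]
This means $\na v(y)-x\in C\eps E_x^\circ=CF_x$ (this polar inclusion is taken from \cite{JM}).

For $y\in E'_x$, the reflected point $y'=2\bar y-y$ also lies in $E'_x$. We have $y-y'\in c_0E_x$ and $\na v(y)-\na v(y')\in C\eps E_x^\circ$, so $(y-y')\cdot(\na v(y)-\na v(y'))\le C\eps$. Lemma \ref{lem:coco} at the points $\na v(y)$ and $\na v(y')$ yields
\[
|y-\bar y|^{1+\tau}\le C\eps^\tau\big(1+\Theta_\tau(\na v(y))+\Theta_\tau(\na v(y'))\big).
\]
We average over $y\in E_x'$. Since the longest semi-axis of $E_x$ is $(\eps\|D^2\vp(x)\|)^{1/2}$, we obtain \eqref{eq:key}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:holder}}
We take $\eta=\eta_0$. Theorem \ref{thm:classical}-(i) gives $\Theta_\alpha\le C$, so \eqref{eq:key} with $\tau=\alpha$ is the bound $\eps\|D^2\vp\|\le C\eps^{2\beta}$. If $|x-x'|\le\eps^{1/(1+\alpha)}$, it implies
\[
|\na\vp(x)-\na\vp(x')|\le C\eps^{\frac{\alpha-1}{1+\alpha}}|x-x'|\le C|x-x'|^\alpha .
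\]

For larger distances, Lemma \ref{lem:coco} shows that
\[
(\na v(y)-\na v(y'))\cdot(y-y')\ge c|y-y'|^{1+1/\alpha}\qquad\forall y,y'\in\O .
\]
We integrate this along the segment joining $y=\na\vp(x)$ to $y'=\na\vp(x')$. We then use \eqref{eq:gap} at $(x,y)$ and at $(x',y')$, comparing in both cases with $z=\frac{y+y'}2$. This gives
\[
c|y-y'|^{1+1/\alpha}\le v(y)+v(y')-2v\big(\tfrac{y+y'}2\big)\le\tfrac12(x-x')\cdot(y-y')+C\eps .
\]
Hence $|y-y'|\le C(|x-x'|^\alpha+\eps^\beta)$, and $\eps^\beta\le|x-x'|^\alpha$ when $|x-x'|\ge\eps^{1/(1+\alpha)}$. \qed

\subsection{Proof of Theorem \ref{thm:MA}}
Fix $x\in\overline\Omega$, let $\bar y=\na\vp(x)$, and set
\[
\Phi(z):=\frac{\vp(x+z)-\vp(x)-\bar y\cdot z}{\eps}=\log\int e^{z\cdot(y-\bar y)/\eps}\,d\pi_x(y)\ge0 .
\]
If $z\in tF_x$, then $z\cdot(y-\bar y)/\eps\le t|y-\bar y|_x$ by \eqref{eq:polar}. The upper bound of Proposition \ref{prop:cond}-(i) thus gives $\Phi\le C$ on $c_1F_x$, for some $c_1\in(0,1)$.

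If $z\notin tF_x$, there is $e\in E_x$ with $z\cdot e>t\eps$. The set $\bar y+\frac{c_0}2\big(e+\{e'\in E_x\,;\,z\cdot e'\ge0\}\big)$ is contained in $\bar y+c_0E_x$, so its $\pi_x$-measure is at least $c$. Hence $\Phi(z)\ge\frac{c_0}2t-C$.

Since $\Omega$ is convex and $x\in\overline\Omega$, the function $t\mapsto t^{-n}|\Omega\cap(x+tF_x)|$ is nonincreasing. The two bounds on $\Phi$ therefore imply
\[
c\,|\Omega\cap(x+F_x)|\le\int e^{-\Phi(x'-x)}\,d\mu(x')\le C\,|\Omega\cap(x+F_x)| .
\]
Now $k(x',\bar y)=k(x,\bar y)e^{-\Phi(x'-x)}$. By the second equation in \eqref{eq:S}, the integral above equals $1/k(x,\bar y)$, which is comparable to $|E_x|$ by Proposition \ref{prop:cond}-(i). Dividing by $|F_x|$ and using \eqref{eq:polar} gives \eqref{eq:MA}.

On $\Omega\cap(x+c_1F_x)$ we have $k(\cdot,\bar y)\ge c\sup k(\cdot,\bar y)$. By Proposition \ref{prop:cond}-(i) for $\psi$, this set lies in a bounded dilation of the covariance ellipsoid of $\pi^{\bar y}$, centered at $\na\psi(\bar y)$. That ellipsoid has diameter at most $C\eps^\beta$ by Theorem \ref{thm:holder} for $\psi$. Since $\Omega\cap(x+F_x)$ is contained in the dilation of $\Omega\cap(x+c_1F_x)$ by $1/c_1$ about $x$, \eqref{eq:diamF} follows. Finally, \eqref{eq:diamF} forces $x+F_x\subset\Omega$ when $\dist(x,\pa\Omega)>C\eps^\beta$. \qed

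\medskip
We can now check that the order $\eps$ in Theorem \ref{thm:comp} is optimal. Take $n=1$ and $f=g=1$ on $(0,1)$. For small $\eps$, Theorem \ref{thm:MA} gives $\vp''(0)\ge c$, and Proposition \ref{prop:cond}-(i) then gives $\vp'(0)\ge c\sqrt\eps$. On the other hand, a Brenier potential from $e^w\mu$ to $\nu$ with $|w|\le\eta$ has derivative at most $e^\eta x$ at the point $x$. Its difference with $\vp$ thus varies by at least $ce^{-\eta}\eps$.

\section{Sobolev regularity}\label{sec:sobolev}

\subsection{Proof of Theorem \ref{thm:sobolev}}
By Proposition \ref{prop:cond}-(i), the normalized Lebesgue measure on $E_x'$ is bounded by $C\pi_x$. Inequality \eqref{eq:key} with $\tau=1$ thus gives
\begin{equation}\label{eq:dom}
\|D^2\vp(x)\|\le C+C\int_{E'_x}\Theta_1(\na v(y))\,d\pi_x(y).
\end{equation}
We use Jensen's inequality and the relations $\int\pi_x\,d\mu(x)=\nu\le e^\eta\tilde\nu$ and $\na v\#\tilde\nu=\mu$. For $p>1$ we find
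\begin{equation}\label{eq:transfer}
\int\|D^2\vp\|^p\,d\mu\le C+C\int\Theta_1^p\,d\mu\le C+C\int_\Omega\|D^2u\|^p\,dx,
\end{equation}
where the last step follows from Lemma \ref{lem:max} and the maximal inequality. It remains to take $\eta=\eta_0$ and $p=p_0$, and to apply Theorem \ref{thm:classical}-(ii) to $u$. \qed

\subsection{Proof of Theorem \ref{thm:Wp}}
The density of $\tilde\nu$ is now continuous, but its modulus of continuity depends on $\eps$. The next lemma removes this difficulty.

\begin{lemma}\label{lem:open}
Let $f\in C(\overline\Omega)$, $g\in C(\overline\O)$ and $p<\infty$. Let $U\subset\subset\Omega$, or let $U=\Omega$ if both boundaries are $C^{1,1}$. There exist $\eta\in(0,\eta_0]$ and $C$ with the following property. For every $w\in C(\overline\O)$ with $|w|\le\eta$ and $\int e^wd\nu=1$, the Brenier potential $u$ from $\mu$ to $e^w\nu$ satisfies $\|D^2u\|_{L^p(U)}\le C$.
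\end{lemma}

\begin{proof}
Otherwise there are $w_j\in C(\overline\O)$ with $\|w_j\|_\infty\to0$ whose potentials satisfy $\|D^2u_j\|_{L^p(U)}\to\infty$. The densities $e^{w_j}g$ are continuous and converge uniformly on $\overline\O$, so they share a modulus of continuity. This contradicts Theorem \ref{thm:classical}-(iii).
\end{proof}

We may assume $p>1$. Since $f$ is continuous, $\omega_f(0^+)=0$, and \eqref{eq:v} is available with the value of $\eta$ given by Lemma \ref{lem:open}. When the boundaries are $C^{1,1}$, we take $U=\Omega$ and conclude by \eqref{eq:transfer}.

In general, choose open sets $\Omega'\subset\subset\Omega''\subset\subset U\subset\subset\Omega$. For $x\in\Omega'$ and $y\in E'_x$, we have $\na v(y)\in\Omega\cap(x+CF_x)$ by \eqref{eq:gap}. By \eqref{eq:diamF} and the convexity of $\Omega$, it follows that $|\na v(y)-x|\le C\eps^\beta$. So for $\eps$ below some $\eps_0$ and $x\in\Omega'$, we can replace $\Theta_1$ by $\Theta_1\chi_{\Omega''}$ in \eqref{eq:dom}. In $\Omega''$, Lemma \ref{lem:max} gives
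\[
\Theta_1\le C\mathcal M(\|D^2u\|\chi_U)+C\|D^2u\|_{L^1(\Omega)} .
\]
Arguing as for \eqref{eq:transfer}, we obtain
\[
\|D^2\vp\|_{L^p(\Omega')}\le C\big(1+\|D^2u\|_{L^p(U)}+\|D^2u\|_{L^1(\Omega)}\big)\le C .
\]
For $\eps\ge\eps_0$ we use \eqref{eq:trivial}. \qed

\subsection{Proof of Theorem \ref{thm:conv}}
Let $\psi_0$ be the Brenier potential from $\nu$ to $\mu$. Up to additive constants, $\vp_\eps\to\vp_0$ in $L^1(\mu)$ and $\psi_\eps\to\psi_0$ in $L^1(\nu)$ \cite{NW}. By Theorems \ref{thm:holder} and \ref{thm:sobolev}, the gradients converge uniformly on $\overline\Omega$ and $\overline\O$, and the Hessians converge weakly in $L^{p_0}$.

In view of the uniform bounds, it is enough to show that $D^2\vp_\eps\to H:=D^2\vp_0$ in measure. We recall that $D^2\psi_0(\na\vp_0)=H^{-1}$ a.e.\ \cite{McCann}, so both $H$ and $H^{-1}$ belong to $L^1(\mu)$. We set
\[
\xi=\frac{y-\na\vp_\eps(x)}{\sqrt\eps},\qquad\zeta=\frac{x-\na\psi_\eps(y)}{\sqrt\eps}.
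\]
By \eqref{eq:cov}, $\int\xi\otimes\xi\,d\pi_x=D^2\vp_\eps(x)$ and $\int\zeta\otimes\zeta\,d\pi^y=D^2\psi_\eps(y)$.

\medskip
\noindent{\bf Step 1.} We claim that $B_\eps(x):=-\int\zeta\otimes\xi\,d\pi_x$ converges to the identity $I$ in $L^1(\mu)$. Let $\hat g\in C_c^\infty(\O)$ with $0\le\hat g\le\Lambda$, and let $\rho=1-\hat g/g$. Since $\sqrt\eps\,\na_yk=k\zeta$, an integration by parts gives
\[
-\int\zeta\otimes\xi\,k\,\hat g\,dy=\int\big(\hat g\,I+\sqrt\eps\,\na\hat g\otimes\xi\big)k\,dy .
\]
By the Cauchy-Schwarz inequality,
\[
\int\|B_\eps-I\|\,d\mu\le\Big(\int\rho^2\Delta\psi_\eps\,d\nu\Big)^{\frac12}\Big(\int\Delta\vp_\eps\,d\mu\Big)^{\frac12}+\int|\rho|\,d\nu+C(\hat g)\sqrt\eps .
\]
Theorem \ref{thm:sobolev} shows that the first two terms are small, uniformly in $\eps$, when $\hat g$ is close to $g$ in $L^1$. The claim follows.

\medskip
\noindent{\bf Step 2.} Let $A$ be a Lipschitz field of positive definite matrices on $\overline\Omega$, and let $R=A(x)^{-1/2}\xi+A(x)^{1/2}\zeta$. We have
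\[
\int|R|^2d\pi=\int\Tr(A^{-1}D^2\vp_\eps)\,d\mu+\int\zeta\cdot A(x)\zeta\,d\pi-2\int\Tr B_\eps\,d\mu .
\]
In the second term we replace $A(x)$ by $A(\na\psi_\eps(y))$. By Proposition \ref{prop:cond}-(i) and Theorem \ref{thm:holder}, both for $\psi_\eps$, the error is at most
\[
C\sqrt\eps\int|\zeta|^3d\pi\le C\sqrt\eps\int\|D^2\psi_\eps\|^{3/2}d\nu\le C\eps^\beta .
\]
The new term is $\int\Tr(A(\na\psi_\eps)D^2\psi_\eps)\,d\nu$, which converges to $\int\Tr(AH^{-1})\,d\mu$. Hence
\[
\lim_{\eps\to0}\int|R|^2d\pi=Q(A):=\int\big(\Tr(A^{-1}H)+\Tr(AH^{-1})-2n\big)\,d\mu .
\]

\noindent{\bf Step 3.} Since $D^2\vp_\eps-AB_\eps=A^{1/2}\int R\otimes\xi\,d\pi_x$, we have
\[
\|D^2\vp_\eps-AB_\eps\|^2\le\|A\|\,\Delta\vp_\eps\int|R|^2d\pi_x .
\]
H\"older's inequality and the first two steps give, with $C$ independent of $A$,
\begin{equation}\label{eq:limsup}
\limsup_{\eps\to0}\int\|D^2\vp_\eps-H\|^{\frac23}d\mu\le C\Big(Q(A)\int\|A\|\,d\mu\Big)^{\frac13}+\int\|A-H\|^{\frac23}d\mu .
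\end{equation}
By mollification and dominated convergence, \eqref{eq:limsup} holds for every measurable positive definite $A$ such that $A$ and $A^{-1}$ are bounded.

Let $A_m$ be obtained from $H$ by truncating its eigenvalues to $[1/m,m]$. Then $\|A_m\|\le1+\|H\|$, and the integrand of $Q(A_m)$ is bounded by $\Tr H+\Tr H^{-1}$. Since $A_m\to H$ a.e., the right hand side of \eqref{eq:limsup} tends to $0$ as $m\to\infty$. \qed

\section{Properties of the conditional measures}\label{sec:cond}

\subsection{Densities comparable to a log-concave function}

\begin{lemma}\label{lem:lc}
Let $m$ be a probability measure on $\R^n$ with mean $0$ and covariance $I$. Assume that its density lies between $q$ and $Kq$, with $q$ log-concave.
\begin{itemize}
\item[(i)] There exist $c,C$, depending only on $n$ and $K$, such that $q(y)\le Ce^{-c|y|}$ in $\R^n$ and $q\ge c$ in $\overline B_c(0)$.
\item[(ii)] For every $\sigma>0$ there exist $N=N(n,K,\sigma)$ and a convex set $G$ with $m(G)\ge1-\sigma$, such that every closed half-space meeting $G$ has measure at least $e^{-N}$.
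\end{itemize}
\end{lemma}

\begin{proof}
A log-concave probability density with mean $0$ and covariance $I$ is bounded above by $C(n)$, and bounded below by $c(n)$ on $B_{1/9}(0)$ \cite[Theorem 5.14]{LV}. If its value at a point $y$ is at least $1/e$ times its value at $0$, it is bounded below on the convex hull of $y$ and $B_{1/9}(0)$, which forces $|y|\le C(n)$. By log-concavity along rays, it is then bounded by $Ce^{-c|y|}$.

The log-concave density $q/\int q$ is within a factor $K$ of the density of $m$. Its covariance thus lies between $K^{-1}I$ and $KI$, and its mean has norm at most $\sqrt K$. An affine change of variables now gives the upper bound in (i).

Consequently, the convex sets $G_s=\{q\ge s\}$ satisfy
\[
\int_{\R^n\setminus G_s}(1+|y|)\,dm\le\kappa(s):=K\int(1+|y|)\min\{s,Ce^{-c|y|}\}\,dy,
\]
and $\kappa(s)\to0$ as $s\to0$. For a unit vector $e$, the function $e\cdot y$ has mean $0$, variance $1$ and bounded fourth moment under $m$. By H\"older's inequality, $\int(e\cdot y)_+dm=\frac12\int|e\cdot y|\,dm\ge c_2>0$.

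Fix $s_0$ with $\kappa(s_0)\le c_2/3$. If $y_0\notin G_{s_0}$, there is a unit vector $e$ with $e\cdot y\le e\cdot y_0$ on $G_{s_0}$, and then $c_2\le|y_0|+c_2/3$. Hence $\overline B_{c_2/2}(0)\subset G_{s_0}$, which completes (i).

For (ii), let $s<\min\{s_0,1\}$ and $G=(1-s^2)G_s\subset G_s$. Since $|G_s|\le1/s$,
\[
m(\R^n\setminus G)\le\kappa(s)+Cns^2|G_s|\le\kappa(s)+Cs,
\]
which is at most $\sigma$ for $s$ small. For $y\in G$, the ball $B_{s^2c_2/2}(y)$ is contained in $G_s$ by convexity. A half-space containing $y$ contains half of this ball, so its measure is at least $cs^{2n+1}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cond}}
Since $\psi$ and $\O$ are convex, $q=\lambda k(x,\cdot)\chi_\O$ is log-concave, and the density of $\pi_x$ lies between $q$ and $Kq$. By \eqref{eq:cov}, the affine map $y\mapsto(\eps D^2\vp(x))^{-1/2}(y-\na\vp(x))$ sends $\pi_x$ to a measure satisfying the assumptions of Lemma \ref{lem:lc}. Part (i) of that lemma gives (i).

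Let $x\in\overline\Omega$, and let $y$ belong to the set given by Lemma \ref{lem:lc}-(ii), written in the original variables. For $z\in\overline\Omega$, we restrict the following integral to the half-space $\{y'\,;\,(z-x)\cdot(y'-y)\ge0\}$:
\[
e^{(\vp(z)-\vp(x))/\eps}=\int e^{(z-x)\cdot y'/\eps}\,d\pi_x(y')\ge e^{-N}e^{(z-x)\cdot y/\eps}.
\]
This says that $\Gamma(x,y)\le N\eps$. Hence $\pi_x(\pa_{N\eps}\vp(x))\ge1-\sigma$. For $A$ and $B$ as in \eqref{eq:ineq1}, we get
\[
\nu(B)\ge\int_A\pi_x(B)\,d\mu(x)\ge(1-\sigma)\mu(A).
\]

Next fix $y$. The function $\Gamma(\cdot,y)$ is convex and vanishes at some $x_0\in\overline\Omega$, so $\Gamma(\frac{x+x_0}2,y)\le\frac12\Gamma(x,y)$. A change of variables gives
\[
\int_\Omega e^{-\Gamma(x,y)/2\eps}dx\le2^n\int_\Omega e^{-\Gamma(x,y)/\eps}dx .
\]
The measure $\pi^y$ is proportional to $e^{-\Gamma(\cdot,y)/\eps}\mu$, so $\int e^{\Gamma/2\eps}d\pi^y\le2^nK$. After increasing $N$, Markov's inequality yields $\pi^y(S(y,N\eps))\ge1-\sigma$. Integrating over $y\in B$ with respect to $\nu$ gives \eqref{eq:ineq2}. \qed

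\appendix

\section{Discretized measures}
In computations, $\mu$ and $\nu$ are replaced by sums of Dirac masses. The uniform estimates survive when the mesh is no larger than $\eps$. We write $W_\infty(\mu,\mu')\le\eps$ when $\mu$ and $\mu'$ have a coupling supported in $\{|x-x'|\le\eps\}$.

\begin{corollary}
Let $0<\eps\le1$, and let $\mu',\nu'$ be probability measures with $W_\infty(\mu,\mu')\le\eps$ and $W_\infty(\nu,\nu')\le\eps$. Let $(\vp',\psi')$ solve \eqref{eq:S} for $\mu'$ and $\nu'$. There exist $\alpha'>0$, $p'>1$ and $C$, depending only on $n,\lambda,\Lambda,\Omega,\O$, such that
\[
\|\na\vp'\|_{C^{\alpha'}(\overline\Omega)}+\|D^2\vp'\|_{L^{p'}(\Omega)}\le C .
\]
\end{corollary}

\begin{proof}
Let $B_R(0)$ contain the closed unit neighborhoods of $\Omega$ and $\O$, so that $\vp'$ and $\psi'$ are $R$-Lipschitz. Define
\[
\vp(x)=\eps\log\int e^{(x\cdot y-\psi'(y))/\eps}d\nu(y),\qquad\psi(y)=\eps\log\int e^{(x\cdot y-\vp(x))/\eps}d\mu(x).
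\]
For $|x|\le2R$, moving $y$ by at most $\eps$ changes $e^{(x\cdot y-\psi'(y))/\eps}$ by a factor at most $e^{3R}$. Hence $|\vp-\vp'|\le3R\eps$ in $B_{2R}(0)$. In the same way, $|\psi-\psi'|\le6R\eps$ in $\O$.

The measure $\nu''=e^{(\psi-\psi')/\eps}\nu$ has mass one by Fubini's theorem, and $(\vp,\psi)$ solves \eqref{eq:S} for $\mu$ and $\nu''$. Theorems \ref{thm:holder} and \ref{thm:sobolev} therefore apply to $\vp$, with the density bounds $e^{-6R}\lambda$ and $e^{6R}\Lambda$.

For $|x|\le2R$, we bound the covariance in \eqref{eq:cov} for $\vp'$ by the second moment about $\na\vp(x)$. Using the coupling of $\nu'$ and $\nu$ once more, we get
\[
0\le D^2\vp'(x)\le2e^{6R}\big(D^2\vp(x)+\eps I\big).
\]
This gives the Sobolev bound. Integrating twice along segments, it also gives $0\le\vp'(z)-\vp'(x)-\na\vp'(x)\cdot(z-x)\le C|z-x|^{1+\alpha'}$ in $B_{2R}(0)$, which implies the H\"older bound in $B_R(0)$.
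\end{proof}

\end{document}
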